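\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\F}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title{Pseudorandomness of rounded squares and Legendre symbols from learning with errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study functions $a\mapsto f(a\cdot s)$, where $s\in\F^n$ is secret, $a$ is uniform and $f$ is a fixed map on the prime field $\F$. When $f(x)$ is the rounding of $x^2 \bmod q$, we prove that the values are pseudorandom for a fixed polynomial modulus and any polynomial number of samples, assuming only the polynomial hardness of learning with errors (LWE). The reduction preserves the number of samples and the advantage. We prove the same for the Legendre symbol modulo a public prime, from LWE with a subexponential modulus.
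\end{abstract}

\section{Introduction}
\subsection{Model and result}

The subject of this paper is the removal of noise from the learning with errors problem. Let $q$ be an odd prime, $k\geq 1$ an integer and $g$ a probability distribution on $\Z$. In the problem $\LWE_{k,q,g}$ a secret $t$ is drawn uniformly from $\F^k$. One has to distinguish $m$ independent samples
\[
(\alpha,\ \alpha\cdot t+e),\qquad \alpha\text{ uniform in }\F^k,\quad e\sim g,
\]
from $m$ independent uniform elements of $\F^{k+1}$. The advantage $\Adv_{\LWE}(\cB)$ of an algorithm $\cB$ is the absolute difference between its two acceptance probabilities. Our assumption on the error is the following.
\begin{itemize}
\item[$(H)$] The law $g$ is given by a table of rational numbers, and is supported in a set of $R\geq 2$ consecutive integers.
\end{itemize}

In the noiseless model, the error is replaced by a deterministic loss of information. Fix a map $f$ from $\F$ to a finite set and a dimension $n>k$, and draw $s$ uniformly from $\F^n$. One now has to distinguish
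\begin{equation}\label{model}
\big(a_i,\ f(a_i\cdot s)\big)_{1\leq i\leq m}\qquad\text{from}\qquad \big(a_i,\ f(X_i)\big)_{1\leq i\leq m},
\end{equation}
where the $a_i\in\F^n$ and the $X_i\in\F$ are independent and uniform. We write $\Adv_f(\cA)$ for the advantage of an algorithm $\cA$. In an asymptotic setting, $f$ is called \emph{pseudorandom} if this advantage is negligible for all polynomial-size circuits. The parameters $q$, $n$ and $f$ are then fixed before the circuit, so $m$ may be any polynomial.

Let $[z]\in\{0,\dots,q-1\}$ be the least representative of $z\in\F$. The choice $f(x)=\lfloor p[x]/q\rfloor$ is the learning with rounding (LWR) problem of Banerjee, Peikert and Rosen \cite{BPR}. They reduced LWE to it for superpolynomial $q$, and asked whether a polynomial modulus is enough. We show that it is enough if the inner product is squared before it is rounded. For an integer $p\geq 2$, define the \emph{rounded square}
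\begin{equation}\label{square}
f(x)=\Big\lfloor \frac{p\,[x^2]}{q}\Big\rfloor\in\{0,\dots,p-1\}.
\end{equation}
For $p=2$ this bit tells in which half of $\{0,\dots,q-1\}$ the square falls. We have two main results.

\begin{theorem}\label{th:square}
Let $f$ be the rounded square. Assume $(H)$ and
\begin{equation}\label{size}
\sqrt q\ \geq\ 2^{40}\,p^4R^{28}(1+\ln q)^2 .
\end{equation}
For every $m$ and every algorithm $\cA$ for (\ref{model}), there is an algorithm $\cB$ for $\LWE_{k,q,g}$ that uses $m$ samples, calls $\cA$ once, and satisfies
\[
\Adv_f(\cA)\leq \Adv_{\LWE}(\cB)+q^{-n}.
\]
The rest of its running time is polynomial in $q$, $n$, $m$ and the size of the table of $g$.
\end{theorem}

The number of samples does not appear in (\ref{size}).

\begin{remark}\label{rem:bias}
As in LWR when $p$ does not divide $q$, the reference label $f(X)$ is close to uniform but not exactly uniform. By Proposition \ref{prop:count} below, each value has probability $1/p+O(q^{-1/2}\ln^2q)$. For fixed $p$, the sum modulo $p$ of $\lceil\ln k\rceil$ such labels is uniform up to a negligible error when $q\geq k$. Adding that many independent copies thus gives a weak pseudorandom function in the usual sense.
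\end{remark}

The second result concerns the power residue symbol $f(x)=x^{(q-1)/r}$, where $r\geq2$ divides $q-1$. The Legendre symbol is the case $r=2$.

\begin{theorem}\label{th:legendre}
Let $f(x)=x^{(q-1)/r}$. Assume $(H)$ and $q\geq R^2r^{2R}$. For every $m$ and every algorithm $\cA$ for (\ref{model}), there is an algorithm $\cB$ for $\LWE_{k,q,g}$ that uses $m$ samples, calls $\cA$ once, and satisfies
\[
\Adv_f(\cA)\leq \Adv_{\LWE}(\cB)+2m/q+q^{-n}.
\]
The rest of its running time is polynomial in $\log q$, $n$ and $m$. It receives as advice one element of $\F$, which depends only on $q$, $r$ and $R$. No advice is needed if $r=2$ and $q\equiv1$ modulo $8$ and modulo every odd prime up to $R$.
\end{theorem}

We now specialize to the standard error. By \emph{Gaussian LWE} we mean the case where $e$ is the integer nearest to a real variable with density proportional to $\exp(-\pi x^2/(9k))$. By \cite{Regev}, and \cite{PRS} for general moduli, there is a quantum reduction to this decision problem, running in time polynomial in $k$ and $\log q$, from the worst-case lattice problems GapSVP and SIVP in dimension $k$ with approximation factor $\widetilde O(q\sqrt k)$.

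\begin{corollary}\label{cor:gauss}
Let $k<n\leq k^{O(1)}$ and let $q=q(k)$ be prime. Assume that polynomial-size circuits have negligible advantage for Gaussian LWE with dimension $k$ and modulus $q$.
\begin{enumerate}
\item[(i)] If $p$ is fixed and $k^{29}\leq q\leq k^{O(1)}$, then the rounded square is pseudorandom.
\item[(ii)] If $5\sqrt k\ln k\leq\log_2 q\leq k^{O(1)}$, then the Legendre symbol is pseudorandom.
\end{enumerate}
\end{corollary}

The lattice approximation factor is polynomial in (i). In (ii) it can be taken to be $2^{O(\sqrt k\ln k)}$. Since the rounded square depends on one linear form with polynomially many values, we also get a lower bound for learning.

\begin{corollary}\label{cor:learn}
Under the assumptions of Corollary \ref{cor:gauss}(i), no polynomial-time algorithm learns polynomial-size majority circuits of depth two from noiseless uniform examples on $\{0,1\}^N$, with error at most $1/10$ and probability at least $2/3$. The algorithm may output any efficiently computable hypothesis. The same holds for ReLU networks with one hidden layer.
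\end{corollary}

\begin{remark}\label{rem:scope}
Two neighbouring questions are not settled here. Theorem \ref{th:square} does not cover the original map $\lfloor p[x]/q\rfloor$, and Remark \ref{rem:interval} explains why the method cannot. Theorem \ref{th:legendre} needs a vector key, and says nothing about the Legendre symbol of $a+s$ with a scalar key $s$. Also, we have not tried to optimize the exponents in (\ref{size}).
\end{remark}

The first reductions from LWE to LWR with a polynomial modulus are those of Alwen, Krenn, Pietrzak and Wichs \cite{AKPW} and of Bogdanov, Guo, Masny, Richelson and Rosen \cite{BGMRR}. In both, the modulus has to grow with the number of samples. Newton and Richelson \cite{NR} showed that a natural class of sample-by-sample reductions cannot remove this dependence. Unboundedly many samples have been reached by changing the problem. Montgomery \cite{Mo} introduced a deterministic variant in which one rounds to a lattice. Kim \cite{Kim} and Ding, Jain and Komargodski \cite{DJK} chain several LWE instances, each supplying the error of the next, and \cite{DJK} obtain in this way pseudorandom functions in $\mathsf{NC}^1$ for any polynomial modulus-to-noise ratio. The work closest to ours is that of Qian \cite{Qian}. There the input is a uniform matrix and the label is a ``quotient rounding'' of its product with the secret. This gives pseudorandomness in $\mathsf{TC}^0$ with fixed polynomial parameters, together with consequences for learning. To our knowledge, Theorem \ref{th:square} is the first reduction from LWE to a deterministic function of a \emph{single} inner product, with a polynomial modulus and no bound on the number of samples.

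The Legendre symbol was proposed as a source of pseudorandom bits by Damg{\aa}rd \cite{Da}, and is attractive in multiparty computation \cite{GRRSS}. The lack of a reduction from a standard assumption is discussed in \cite{SHB}. Corrigan-Gibbs and Wu \cite{CW} gave one from quadratic residuosity, for random offsets and a \emph{secret} prime. We know of no earlier reduction for a public prime.

As for Corollary \ref{cor:learn}, Klivans and Sherstov \cite{KS} derived the hardness of learning depth-two circuits from lattice problems, for a non-uniform distribution of examples. For uniform examples, Chen, Gollakota, Klivans and Meka \cite{CGKM} assume the hardness of LWR with a polynomial modulus, and Vardi \cite{Va} assumes subexponential hardness of LWE.

\subsection{The idea of the proof}

An LWE sample can be read as a random vector whose inner product with a hidden vector equals $e$. By scaling and shifting the sample, one can turn this inner product into $x+de$, for any chosen $x\in\F$ and $d\in\F^*$. We call a set \emph{divisible} if its uniform distribution is a mixture of such affine images of $g$. If every fibre of $f$ is divisible, one can produce correctly labelled samples of (\ref{model}) without knowing the secret. The passage from errors that are uniform on a fibre to labelled samples is in the spirit of \cite{BGMRR}, and moving Gaussian errors onto a fibre by random affine maps is also the plan of \cite{Qian}. The word ``divisible'' is borrowed from random matrix theory, where a result is first proved for laws with a small Gaussian component \cite{Jo} and then transferred by showing that the law of interest is very close to one of these \cite{EPRSY}.

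There are two difficulties. The first is at the boundary of a fibre. The error takes both signs, so each point of the fibre must be the middle of a long arithmetic progression that stays in the fibre. The endpoint of an interval is not. Squaring removes this obstruction, because
\begin{equation}\label{parabola}
(x+id)^2=x^2+(2xd)\,i+d^2\,i^2 .
\end{equation}
Modulo $q$, one can choose $d$ so that $d^2$ is small and of a prescribed sign, while $2xd$ is no larger in absolute value. The square then moves in the same direction for positive and for negative $i$.

The second difficulty is that the mixture must be exact. Equidistribution gives errors that are negative powers of $q$, and these are visible with polynomially many samples. We correct them one point at a time. In a product of two independent shifted copies of the error, either factor can be taken from the LWE sample while the reduction draws the other. The reduction can forbid the value $0$ in its own factor. This gives two divisible measures that differ by exactly one atom. Correcting an approximate decomposition by local modifications is familiar from fractional design theory, see e.g.\ \cite{BKLMO}.

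For the power residue symbol both difficulties disappear once a single run of consecutive residues is known, since multiplication moves this run uniformly over each fibre.

Section \ref{sec:div} contains the reduction, the correction of atoms, and the divisibility of the fibres of the rounded square. The theorems and corollaries are deduced in Section \ref{sec:proofs}. Two classical character sum estimates are proved in the appendices. Algorithms are allowed to sample exactly from rational tables and from the uniform laws on $\F$, $\F^*$ and $\mathrm{GL}_n(\F)$. With fair coins this adds an error $2^{-\lambda}$ at a cost polynomial in $\lambda$.

\section{Divisible sets}\label{sec:div}

Assume $(H)$. We identify measures on $\F$ with functions on $\F$, and write $\delta_x$ for the unit mass at $x$.

\begin{definition}
For $x\in\F$ and $d\in\F^*$, let $g_{x,d}$ be the law of $x+de$, where $e\sim g$. A measure on $\F$ is \emph{divisible} if it is a linear combination of the $g_{x,d}$ with nonnegative coefficients. A set $S\subset\F$ is divisible if $\one_S$ is.
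\end{definition}

\subsection{The reduction}

\begin{proposition}\label{prop:red}
Let $(y,x,d)$ be a random triple with $x\in\F$ and $d\in\F^*$, independent of $e\sim g$. Suppose that the law of $(y,x+de)$ is within total variation distance $\eta$ of the law of $(f(X),X)$, where $X$ is uniform in $\F$. Then for every $\cA$ there is an algorithm $\cB$ with
\[
\Adv_f(\cA)\leq\Adv_{\LWE}(\cB)+2m\eta+q^{-n}.
\]
It uses $m$ samples and $m$ independent copies of the triple, performs polynomially many field operations, and calls $\cA$ once.
\end{proposition}

\paragraph{Proof of Proposition \ref{prop:red}:}
The algorithm draws one uniform matrix $G\in\mathrm{GL}_n(\F)$. For each input sample $(\alpha,\beta)$ it draws a fresh triple $(y,x,d)$ and a fresh uniform $\rho\in\F^{n-k-1}$, and sets
\[
a'=(d\alpha,\ d\beta+x,\ \rho)\in\F^n .
\]
It runs $\cA$ on the $m$ pairs $(Ga',y)$.

Suppose first that $\beta=\alpha\cdot t+e$. Fix $t$ and put $s'=(-t,1,0)\neq0$, so that $a'\cdot s'=x+de$. Given $(y,x,d,e)$, the vector $(d\alpha,\rho)$ is uniform, since $d\neq0$. Hence $a'$ is uniform on the hyperplane $\{a: a\cdot s'=x+de\}$. If $(y,x+de)$ had exactly the law of $(f(X),X)$, then $a'$ would be uniform in $\F^n$, with $y=f(a'\cdot s')$. So $(a',y)$ is within distance $\eta$ of that law, independently for each sample. Next, $Ga'\cdot s=a'\cdot s'$ for $s=(G^{\mathsf T})^{-1}s'$. This $s$ is uniform in $\F^n\setminus\{0\}$, and each fixed $G$ preserves the uniform law on $\F^n$. The input of $\cA$ is therefore within distance $m\eta+q^{-n}$ of the first distribution in (\ref{model}).

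Suppose now that $(\alpha,\beta)$ is uniform. Then $a'$ is uniform and independent of $(y,x,d)$, and the law of $y$ is within $\eta$ of that of $f(X)$. The input of $\cA$ is within distance $m\eta$ of the second distribution in (\ref{model}). $\square$

\begin{remark}\label{rem:interval}
Let $g$ be a truncated Gaussian whose two extreme atoms have mass less than $1/q$. Then the interval $I=\{0,\dots,h-1\}$, with $1\leq h\leq(q+1)/2$, is not divisible. Indeed $d$ and $-d$ never both lie in $I$ for $d\neq0$. A measure $g_{x,d}$ supported in $I$ can thus charge $0$ only through an extreme atom. The coefficients of a decomposition would sum to $h\leq q$, so the mass at $0$ would be less than $1$.
\end{remark}

\subsection{Correction of a single atom}

The purpose of this subsection is to replace the equality in the definition of divisibility by two inequalities. From here to the end of Section \ref{sec:div} we set
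\[
L=R^2,\qquad \gamma=\max_j g(j)\geq 1/R,
\]
and we assume $q>L$. Let $g_0$ be a translate of $g$ with $g_0(0)=\gamma$. It is supported in $\{1-R,\dots,R-1\}$. Let $g_+$ be a translate of $g$ supported in $\{1,\dots,R\}$. Define
\begin{equation}\label{defb}
b(i)=\sum_{j\neq0,\ jl=i}g_0(j)\,g_+(l)\quad(i\in\Z),\qquad b_{x,d}=\sum_{i}b(i)\,\delta_{x+id}.
\end{equation}
The function $b$ is supported in $\{i:0<|i|<L\}$ and has total mass $1-\gamma$.

\begin{lemma}\label{lem:atom}
For all $x\in\F$, $d\in\F^*$ and $\theta\in[0,\gamma]$, the measure $b_{x,d}+\theta\delta_x$ is divisible.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:atom}:}
Let $e_0\sim g_0$ and $e_+\sim g_+$. For an integer $j$ with $0<|j|\leq R$ we have $jd\neq0$ in $\F$. The laws of $x+jd\,e_0$ and of $x+jd\,e_+$ are therefore both of the form $g_{x',jd}$. By (\ref{defb}),
\[
\sum_{j\neq0}g_0(j)\,\mathrm{Law}(x+jd\,e_+)=b_{x,d},\qquad
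\sum_{l=1}^Rg_+(l)\,\mathrm{Law}(x+ld\,e_0)=b_{x,d}+\gamma\delta_x .
\]
This proves the cases $\theta=0$ and $\theta=\gamma$. The others are convex combinations of these two. $\square$

\medskip
To nonnegative weights $\mu(x,d)$ on $\F\times\F^*$ we associate the functions
\begin{equation}\label{CM}
C=\sum_{x,d}\mu(x,d)\,b_{x,d},\qquad M(x)=\sum_d\mu(x,d).
\end{equation}

\begin{proposition}\label{prop:sandwich}
If $C\leq\one_S\leq C+\gamma M$ at every point of $\F$, then $S$ is divisible.
\end{proposition}

\paragraph{Proof of Proposition \ref{prop:sandwich}:}
Put $\theta(x)=(\one_S(x)-C(x))/M(x)$ if $M(x)>0$, and $\theta(x)=0$ otherwise. By assumption $0\leq\theta\leq\gamma$ and $\theta M=\one_S-C$. Hence
\[
\sum_{x,d}\mu(x,d)\big(b_{x,d}+\theta(x)\delta_x\big)=C+\theta M=\one_S ,
\]
and Lemma \ref{lem:atom} applies to every term. $\square$

\subsection{Equidistribution on a parabola}

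We need to know that the two coefficients in (\ref{parabola}) can be prescribed almost independently. An \emph{interval} of $\F$ is the image of a set of at most $q$ consecutive integers. Put
\[
E=\sqrt q\,(1+\ln q)^2 .
\]

\begin{proposition}\label{prop:count}
Let $J,J'$ be intervals of $\F$, and let $\mathcal N_x$ be the number of $d\in\F^*$ such that $2xd\in J$ and $d^2\in J'$. If $x\neq0$, then
\[
\big|\mathcal N_x-|J||J'|/q\big|\leq E .
\]
If $0\in J$, the lower bound $\mathcal N_x\geq|J||J'|/q-E$ also holds for $x=0$.
\end{proposition}

The proof is in Appendix \ref{app:count}.

\subsection{The fibres of the rounded square}

This subsection establishes the main step of the paper.

\begin{proposition}\label{prop:main}
Assume $(H)$ and (\ref{size}). Every fibre of the rounded square is divisible. A decomposition with rational coefficients can be computed in time polynomial in $q$ and the size of the table of $g$.
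\end{proposition}

Fix a fibre $S$. It has the form $S=\{x:[x^2]\in I\}$, where $I=\{y_-,\dots,y_+\}\subset\{0,\dots,q-1\}$ and $|I|\geq\lfloor q/p\rfloor\geq q/(2p)$. The \emph{depth} of a point $x\in S$ is
\[
h(x)=\min\big([x^2]-y_-,\ y_+-[x^2]\big).
\]
If $0\in S$, then $y_-=0$ and so $h(0)=0$. For a pair $(x,d)$, we write $u$ and $w$ for the representatives in $(-q/2,q/2)$ of $2xd$ and $d^2$. Thus $(x+id)^2=x^2+ui+wi^2$ in $\F$.

We shall verify the hypothesis of Proposition \ref{prop:sandwich} for a sum of weights $\mu_1+\mu_2$. The first treats the points of large depth and the second the points near the edges. We write $C_1,M_1$ and $C_2,M_2$ for the corresponding functions (\ref{CM}).

\subsubsection{Choice of the scales}

Set
\[
W=\Big\lfloor\frac{q}{12pR^4}\Big\rfloor,\qquad
U=\Big\lfloor\frac{W^2}{32R^4q}\Big\rfloor,\qquad
V=\Big\lfloor\frac{U}{32R^3}\Big\rfloor,
\]
\[
T=2LU,\qquad K=\frac{(2U+1)(2V+1)}{q},\qquad \varepsilon=\frac1{8R}.
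\]
By (\ref{size}) we have $q\geq2^{80}p^8R^{56}$. Using $\lfloor z\rfloor\geq z/2$ for $z\geq1$, we get successively
\[
W\geq\frac{q}{24pR^4},\qquad U\geq\frac{q}{2^{16}p^2R^{12}},\qquad V\geq\frac{q}{2^{22}p^2R^{15}} .
\]
Both $K\geq4UV/q$ and $W^2/q$ are therefore at least $q/(2^{36}p^4R^{27})$, which is at least $16RE$ by (\ref{size}). Also $2LV/U\leq1/(16R)$. It follows that
\begin{equation}\label{s1}
\frac{2LV}{U}+\frac EK\leq\varepsilon,\qquad LU+L^2V\leq T,\qquad E\leq\frac{W^2}{q}.
\end{equation}
Next, $3WL^2\leq q/(4p)$ and $2T=4R^2U\leq W\leq q/(4p)$. Together with $32R^4qU\leq W^2$, this gives
\begin{equation}\label{s2}
2T+3WL^2\leq|I|,\qquad \frac{8TRq}{W^2}\leq\frac1{2R}.
\end{equation}

\subsubsection{The bulk}

Let $\cD(x)$ be the set of $d\in\F^*$ with $|u|\leq U$ and $|w|\leq V$. Define
\[
\mu_1(x,d)=\frac1{(1-\varepsilon)K}\quad\text{if }x\in S,\ h(x)\geq T\text{ and }d\in\cD(x),
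\]
and $\mu_1(x,d)=0$ otherwise.

\begin{lemma}\label{lem:bulk}
The function $C_1$ vanishes outside $S$, and $C_1\leq1-1/(2R)$ everywhere. If $z\in S$ and $h(z)\geq2T$, then $C_1(z)+\gamma M_1(z)\geq1$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:bulk}:}
If $\mu_1(x,d)>0$ and $|i|<L$, then $|ui+wi^2|\leq LU+L^2V\leq T\leq h(x)$. Hence $x+id\in S$, and $C_1$ vanishes outside $S$.

For $z\in\F$ and $0<|i|<L$, let $n_i(z)$ be the number of $d\in\F^*$ with $\mu_1(z-id,d)>0$. Then
\begin{equation}\label{C1}
C_1(z)=\frac1{(1-\varepsilon)K}\sum_ib(i)\,n_i(z).
\end{equation}
In the rest of the proof $x=z-id$, so that
\begin{equation}\label{slide}
2zd=2xd+2id^2 .
\end{equation}

We begin with the upper bound. If $d$ is counted by $n_i(z)$, then $|w|\leq V$, and by (\ref{slide}) the element $2zd$ has a representative of absolute value at most $U+2LV$. For $z\neq0$, Proposition \ref{prop:count} and (\ref{s1}) give
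\[
n_i(z)\leq\frac{(2U+1+4LV)(2V+1)}{q}+E\leq K\Big(1+\frac{2LV}U\Big)+E\leq(1+\varepsilon)K .
\]
For $z=0$ we would have $x^2=i^2w$ with $|i^2w|<T$. Then $[x^2]<T$ or $[x^2]>q-T$, and in either case $x$ cannot be a point of $S$ of depth at least $T$. So $n_i(0)=0$. Since $b$ has mass $1-\gamma$, formula (\ref{C1}) yields, for every $z$,
\[
C_1(z)\leq(1-\gamma)\frac{1+\varepsilon}{1-\varepsilon}\leq\Big(1-\frac1R\Big)\Big(1+\frac1{2R}\Big)\leq1-\frac1{2R}.
\]

We turn to the lower bound. Let $z\in S$ have depth at least $2T$; in particular $z\neq0$. Consider any $d\in\F^*$ such that $|w|\leq V$ and $2zd$ has a representative $u'$ with $|u'|\leq U-2LV$. By (\ref{slide}), $d\in\cD(x)$. Moreover $x^2=z^2-u'i+wi^2$ and $|-u'i+wi^2|\leq T$, so $x\in S$ and $h(x)\geq T$. Every such $d$ is thus counted by $n_i(z)$, and
\[
n_i(z)\geq\frac{(2U+1-4LV)(2V+1)}{q}-E\geq(1-\varepsilon)K .
\]
By (\ref{C1}), $C_1(z)\geq1-\gamma$. Finally $|\cD(z)|\geq K-E\geq(1-\varepsilon)K$, whence $M_1(z)\geq1$. $\square$

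\subsubsection{The edges}

Let $Z=\{x\in S:h(x)<2T\}$. At most $4T$ values of $[x^2]$ occur in $Z$, so $|Z|\leq8T$. For $x\in Z$, put $\sigma(x)=1$ if $[x^2]-y_-<2T$, and $\sigma(x)=-1$ otherwise. This sign points towards the inside of $I$. Let $\cE(x)$ be the set of $d\in\F^*$ such that
\[
|u|\leq W\qquad\text{and}\qquad W\leq\sigma(x)\,w\leq2W .
\]
By Proposition \ref{prop:count}, whose lower bound applies here to $x=0$ as well, and by (\ref{s1}),
\begin{equation}\label{Ex}
|\cE(x)|\geq 2W^2/q-E\geq W^2/q .
\end{equation}
Define $\mu_2(x,d)=R/|\cE(x)|$ if $x\in Z$ and $d\in\cE(x)$, and $\mu_2(x,d)=0$ otherwise.

\begin{lemma}\label{lem:edge}
The function $C_2$ vanishes outside $S$, and $C_2\leq1/(2R)$ everywhere. On $Z$ one has $\gamma M_2\geq1$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:edge}:}
Let $x\in Z$ and $d\in\cE(x)$. For every integer $i$ with $|i|<L$,
\[
0\leq W(i^2-|i|)\leq\sigma(x)\,(ui+wi^2)\leq3WL^2 .
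\]
So the integer $[x^2]+ui+wi^2$ is obtained by starting at distance less than $2T$ from an endpoint of $I$ and moving inwards by at most $3WL^2$. By (\ref{s2}) it lies in $I$. Hence $x+id\in S$, and $C_2$ vanishes outside $S$.

Fix $z\in\F$ and $0<|i|<L$. Since $i$ is invertible in $\F$, for each $x\in Z$ there is at most one $d$ with $x+id=z$. By (\ref{Ex}) and (\ref{s2}),
\[
C_2(z)\leq\sum_ib(i)\,|Z|\,\frac{Rq}{W^2}\leq\frac{8TRq}{W^2}\leq\frac1{2R}.
\]
The last assertion holds because $M_2=R$ on $Z$ and $\gamma\geq1/R$. $\square$

\paragraph{Proof of Proposition \ref{prop:main}:}
Take $\mu=\mu_1+\mu_2$. By Lemmas \ref{lem:bulk} and \ref{lem:edge}, the function $C=C_1+C_2$ vanishes outside $S$ and is at most $1$, that is $C\leq\one_S$. The inequality $C+\gamma M\geq1$ holds on $S\setminus Z$ by Lemma \ref{lem:bulk}, and on $Z$ by Lemma \ref{lem:edge}. Proposition \ref{prop:sandwich} shows that $S$ is divisible.

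The weights $\mu$ are found by enumerating the pairs $(x,d)$. The functions $C$, $M$ and $\theta$, and the coefficients given by Lemma \ref{lem:atom}, are then explicit rational expressions in $\mu$ and $g$. They have bounded depth and polynomially many terms, so they can be computed exactly in polynomial time. $\square$

\section{Proof of Theorem \ref{th:square} and Theorem \ref{th:legendre}}\label{sec:proofs}

\paragraph{Proof of Theorem \ref{th:square}:}
For $0\leq y<p$, Proposition \ref{prop:main} provides coefficients $\omega_y(x,d)\geq0$ such that
\[
\one_{f^{-1}(y)}=\sum_{x,d}\omega_y(x,d)\,g_{x,d}.
\]
Comparing total masses and summing over $y$ gives $\sum_{y,x,d}\omega_y(x,d)=q$. Draw the triple $(y,x,d)$ with probability $\omega_y(x,d)/q$. For every label $j$ and every $z\in\F$,
\[
\mathbb P(y=j,\ x+de=z)=\frac1q\,\one_{f^{-1}(j)}(z).
\]
This is exactly the law of $(f(X),X)$, and Proposition \ref{prop:red} applies with $\eta=0$. $\square$

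\paragraph{Proof of Theorem \ref{th:legendre}:}
By Proposition \ref{prop:run} in Appendix \ref{app:run}, there is $c\in\F$ such that
\begin{equation}\label{run}
f(c+1)=\dots=f(c+R)=1 .
\end{equation}
This element is the advice. Let $e_*$ be an integer such that $g$ is supported in $\{e_*+1,\dots,e_*+R\}$. Draw $d$ uniformly from $\F^*$, and set $x=d(c-e_*)$ and $y=f(d)$. Then
\[
x+de=d\,(c+e-e_*).
\]
For each possible value of $e$, the second factor is nonzero and has $f(c+e-e_*)=1$. Hence $x+de$ is uniform in $\F^*$, and $f(x+de)=f(d)=y$ by multiplicativity. Proposition \ref{prop:red} applies with $\eta=1/q$.

Suppose that $r=2$ and that $q\equiv1$ modulo $8$ and modulo every odd prime up to $R$. By quadratic reciprocity every prime up to $R$ is a square modulo $q$. So (\ref{run}) holds with $c=0$. $\square$

\paragraph{Proof of Corollary \ref{cor:gauss}:}
Let $B=\lceil\sqrt k\ln k\rceil$. The Gaussian error exceeds $B$ in absolute value with probability at most $2\exp(-\pi(\ln k)^2/9)$. Condition it on $|e|\leq B$ and approximate the probabilities to $k$ bits. This gives a law $g$ that satisfies $(H)$ with $R=2B+1$ and is at negligible total variation distance from the Gaussian error. With polynomially many samples, the advantages for the two errors differ by a negligible amount.

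In case (i) we have $R^{28}=O(k^{14}\ln^{28}k)$ and $\sqrt q\geq k^{14.5}$, so (\ref{size}) holds for large $k$. In case (ii) we have $2R+2\log_2R=4\sqrt k\ln k+O(\ln k)$, so $q\geq R^22^{2R}$ for large $k$, and $m/q$ is negligible. In both cases the algorithm $\cB$ given by the theorems has polynomial size. $\square$

\paragraph{Proof of Corollary \ref{cor:learn}:}
Let $f$ be the rounded square with $p=2$. Put $\ell=\lceil\log_2q\rceil+k$ and $N=n\ell$. Given $a\in\F^n$, draw $z\in\{0,1\}^N$ uniformly subject to $\sum_{j=0}^{\ell-1}2^jz_{ij}\equiv a_i \pmod q$ for all $i$. This can be done efficiently. If $a$ is uniform, then $z$ is within distance $n2^{-k}$ of uniform. Moreover $f(a\cdot s)=f(\Lambda(z)\bmod q)$, where
\[
\Lambda(z)=\sum_{i,j}[2^js_i]\,z_{ij}\in\{0,\dots,Nq\}.
\]
The label is thus a sum of at most $Nq+1$ indicators $\one_{\Lambda=v}$. With $(\cdot)_+$ the ReLU function,
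\[
\one_{\Lambda=v}=\one_{\Lambda\geq v}-\one_{\Lambda\geq v+1}=(\Lambda-v+1)_+-2(\Lambda-v)_++(\Lambda-v-1)_+ .
\]
The first expression gives a threshold circuit of depth two with polynomially bounded weights, hence a majority circuit of depth two and polynomial size. The second gives a network with one hidden layer.

Run the learner on all the samples but one, and test whether its hypothesis predicts the last label. Under the first distribution in (\ref{model}), this succeeds with probability at least $\frac23\cdot\frac9{10}-o(1)=\frac35-o(1)$. Under the second, it succeeds with probability at most $\frac12+o(1)$, by Remark \ref{rem:bias}. This contradicts Corollary \ref{cor:gauss}(i). $\square$

\appendix
\section{Appendix: Proof of Proposition \ref{prop:count}}\label{app:count}

We use the usual completion method. Let $\psi(z)=\exp(2\pi\sqrt{-1}\,z/q)$, and expand $\one_J(z)=\sum_{\xi\in\F}c_\xi\,\psi(\xi z)$. Then $c_0=|J|/q$. Summing a geometric series gives $|c_\xi|\leq1/(2|\xi|)$ for $0<|\xi|<q/2$, and therefore
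\[
\sum_{\xi\neq0}|c_\xi|\leq\sum_{j=1}^{(q-1)/2}\frac1j\leq\ln q .
\]
Let $c'_\zeta$ be the coefficients of $\one_{J'}$. The number of $d\in\F$ with $2xd\in J$ and $d^2\in J'$ equals
\[
\sum_{\xi,\zeta}c_\xi c'_\zeta\sum_{d\in\F}\psi(2\xi xd+\zeta d^2).
\]
Let $x\neq0$. The term $\xi=\zeta=0$ is $|J||J'|/q$. The terms with $\zeta=0$ and $\xi\neq0$ vanish. For $\zeta\neq0$ the inner sum is a Gauss sum, of modulus $\sqrt q$. The error is thus at most $\sqrt q\,(1+\ln q)\ln q$. Removing $d=0$ changes the count by at most $1$, and the total error is at most $E$.

If $x=0$ and $0\in J$, the condition $2xd\in J$ always holds. The case already proved, with $x=1$ and $J=\F$, gives $\mathcal N_0\geq|J'|-E\geq|J||J'|/q-E$. $\square$

\section{Appendix: Runs of power residues}\label{app:run}

The following fact is classical; see \cite{Pe} for $r=2$.

\begin{proposition}\label{prop:run}
If $r\geq2$ divides $q-1$ and $q\geq R^2r^{2R}$, there is $c\in\F$ such that $c+1,\dots,c+R$ are all nonzero $r$-th powers.
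\end{proposition}

\paragraph{Proof:}
Let $\chi$ be a multiplicative character of order $r$, with $\chi(0)=0$. Weil's bound \cite[Theorem 5.41]{LN} states that if a monic $P\in\F[X]$ is not an $r$-th power and has $D$ distinct roots in its splitting field, then $|\sum_c\chi(P(c))|\leq(D-1)\sqrt q$. The number of suitable $c$ is
\[
r^{-R}\sum_{0\leq j_1,\dots,j_R<r}\ \sum_{c\notin\{-1,\dots,-R\}}\chi\Big(\prod_{i=1}^R(c+i)^{j_i}\Big).
\]
The inner sum is $q-R$ when all the $j_i$ vanish. Otherwise its modulus is at most $(R-1)\sqrt q+R$. The number of suitable $c$ is therefore at least
\[
q\,r^{-R}-(R-1)\sqrt q-R\ \geq\ \sqrt q-R\ >\ 0.\qquad\square
\]

\begin{thebibliography}{99}
\bibitem{AKPW} J. Alwen, S. Krenn, K. Pietrzak and D. Wichs. Learning with rounding, revisited. \emph{CRYPTO} 2013.
\bibitem{BPR} A. Banerjee, C. Peikert and A. Rosen. Pseudorandom functions and lattices. \emph{EUROCRYPT} 2012.
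\bibitem{BKLMO} B. Barber, D. K\"uhn, A. Lo, R. Montgomery and D. Osthus. Fractional clique decompositions of dense graphs and hypergraphs. \emph{J. Combin. Theory Ser. B} 127 (2017).
\bibitem{BGMRR} A. Bogdanov, S. Guo, D. Masny, S. Richelson and A. Rosen. On the hardness of learning with rounding over small modulus. \emph{TCC} 2016-A.
\bibitem{CGKM} S. Chen, A. Gollakota, A. Klivans and R. Meka. Hardness of noise-free learning for two-hidden-layer neural networks. arXiv:2202.05258.
\bibitem{CW} H. Corrigan-Gibbs and D. J. Wu. Legendre sequences are pseudorandom under the quadratic-residuosity assumption. Cryptology ePrint Archive 2024/1252.
\bibitem{Da} I. Damg{\aa}rd. On the randomness of Legendre and Jacobi sequences. \emph{CRYPTO} 1988.
\bibitem{DJK} Y. Ding, A. Jain and I. Komargodski. Pseudorandom functions in $\mathsf{NC}^1$ from LWE/LPN/CDH. arXiv:2608.25213.
\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J. Ram\'irez, B. Schlein and H.-T. Yau. Bulk universality for Wigner matrices. \emph{Comm. Pure Appl. Math.} 63 (2010).
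\bibitem{GRRSS} L. Grassi, C. Rechberger, D. Rotaru, P. Scholl and N. Smart. MPC-friendly symmetric key primitives. \emph{ACM CCS} 2016.
\bibitem{Jo} K. Johansson. Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices. \emph{Comm. Math. Phys.} 215 (2001).
\bibitem{Kim} S. Kim. Key-homomorphic pseudorandom functions from LWE with small modulus. \emph{EUROCRYPT} 2020.
\bibitem{KS} A. Klivans and A. Sherstov. Cryptographic hardness for learning intersections of halfspaces. \emph{J. Comput. System Sci.} 75 (2009).
\bibitem{LN} R. Lidl and H. Niederreiter. \emph{Finite Fields}, second edition. Cambridge University Press, 1997.
\bibitem{Mo} H. Montgomery. A nonstandard variant of learning with rounding with polynomial modulus and unbounded samples. Cryptology ePrint Archive 2018/100.
\bibitem{NR} P. Newton and S. Richelson. A lower bound for proving hardness of learning with rounding with polynomial modulus. \emph{CRYPTO} 2023.
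\bibitem{PRS} C. Peikert, O. Regev and N. Stephens-Davidowitz. Pseudorandomness of Ring-LWE for any ring and modulus. \emph{STOC} 2017.
\bibitem{Pe} R. Peralta. On the distribution of quadratic residues and nonresidues modulo a prime number. \emph{Math. Comp.} 58 (1992).
\bibitem{Qian} C. Qian. Information loss is all you need: $\mathsf{TC}^0$ pseudorandomness from worst-case lattices. arXiv:2611.05136.
\bibitem{Regev} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56 (2009).
\bibitem{SHB} I. A. Seres, M. Horv\'ath and P. Burcsi. The Legendre pseudorandom function as a multivariate quadratic cryptosystem: security and applications. Cryptology ePrint Archive 2021/182.
\bibitem{Va} G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.
\end{thebibliography}

\end{document}
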